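\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\epsi}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title[Liouville theorems for viscosity solutions]{Liouville theorems for viscosity solutions of conformally invariant fully nonlinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Liouville theorem of Caffarelli--Gidas--Spruck was extended to conformally invariant fully nonlinear equations $f(\lambda(A[v]))=1$ by Li--Li for $C^2$ solutions, and by Li--Nguyen--Wang and Chu--Li--Li for $C^{1,1}$ solutions. Li--Nguyen--Wang raised the problem of treating continuous viscosity solutions. We prove the Liouville theorem for such solutions when $f$ is concave, which includes all $\sigma_k$-Yamabe equations. We also prove it when $f$ satisfies a comparability condition that holds for every uniformly elliptic equation and for every equation in dimension two. The cone condition of Chu--Li--Li is replaced by an integral condition that is necessary and sufficient for each such equation.

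For general $f$, the Liouville theorem for viscosity solutions is false. In every odd dimension $n\ge7$ we give an explicit Lipschitz counterexample, with $f$ smooth and strictly elliptic on the cone of positive scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

Caffarelli, Gidas and Spruck \cite{CGS} proved that a metric $e^{2v}|dx|^2$ on $\bR^n$, $n\ge3$, with constant positive scalar curvature is given by a \emph{bubble}
\begin{equation}\label{bubble}
v(x)=\log\frac{a}{1+b^2|x-\bar x|^2},\qquad a,b>0,\quad \bar x\in\bR^n .
\end{equation}
The scalar curvature is a multiple of the trace of the M\"obius Hessian
\[
A[v]=e^{-2v}\Big(-\nabla^2v+\nabla v\otimes\nabla v-\frac12|\nabla v|^2I\Big).
\]
The eigenvalues $\lambda(A[v])$ are invariant under M\"obius transformations of the metric, for all $n\ge2$. This leads to the equation
\begin{equation}\label{eq}
f(\lambda(A[v]))=e^{-pv},\qquad \lambda(A[v])\in\Gamma ,
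\end{equation}
which is conformally invariant for $p=0$ and subcritical for $p>0$. For a bubble, $\lambda(A[v])=2b^2a^{-2}\vec e$, where $\vec e=(1,\dots,1)$.

Let $\sigma_k$ be the $k$-th elementary symmetric function, $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$, and $f_i=\p f/\p\lambda_i$. Our standing assumptions are
\begin{equation}\label{G}
\Gamma\subset\bR^n\text{ is non-empty, open and symmetric},\quad 0\notin\Gamma,\quad\Gamma+\Gamma_n\subset\Gamma,
\end{equation}
\begin{equation}\label{f}
\begin{cases}
f\in C^0(\overline\Gamma)\cap C^{0,1}_{loc}(\Gamma)\text{ is symmetric},\quad f=0\text{ on }\p\Gamma,\\
f_i\ge c(K)>0\text{ a.e. on each compact }K\subset\Gamma,\text{ for all }i.
\end{cases}
\end{equation}
The set $\Gamma$ need not be a cone. In this setting the known results read as follows.

\medskip
\noindent{\bf Theorem A.} (Li--Li \cite{LL2}) Let $n\ge3$, $p=0$, let $\Gamma\subset\Gamma_1$ be a convex cone, and let $f\in C^1(\Gamma)$. Then every $C^2$ solution of \eqref{eq} in $\bR^n$ is a bubble.

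\medskip
\noindent{\bf Theorem B.} (Li--Nguyen--Wang \cite{LNW}) Let $n\ge3$, $p=0$ and $\Gamma\subset\Gamma_1$. Then every locally uniform limit of $C^{1,1}$ solutions of \eqref{eq} on balls exhausting $\bR^n$ is a bubble.

\medskip
\noindent{\bf Theorem C.} (Chu--Li--Li \cite{CLL}) Let $n\ge2$, $p\ge0$, and let $\Gamma$ be a cone with $\lambda^*:=(1,-1,\dots,-1)\notin\overline\Gamma$. If $v\in C^{1,1}_{loc}(\bR^n)$ solves \eqref{eq}, then $p=0$ and $v$ is a bubble.

\medskip
Theorems A and C were stated with no condition on $f$ at $\p\Gamma$, and Theorem B with a weaker one than ours. We use the customary normalization in \eqref{f}, under which viscosity solutions are stable. For $f=\sigma_k^{1/k}$, Theorem A was preceded by \cite{V,CGY,LL1}. See \cite{LN} for limits of $C^2$ solutions and \cite{LLL} for $n=2$.

These theorems leave two questions. The first, with which \cite{LNW} begins, is whether the conclusion holds for continuous viscosity solutions. The proofs above use the strong comparison principle and the Hopf lemma, which \cite{LNW} provides when one of the two competitors is $C^{1,1}$. The second question is which individual equations have the Liouville property. It is shown in \cite{CLL} that every cone with $\lambda^*\in\overline\Gamma$ carries \emph{some} $f$ for which the property fails, and an extension to suitable non-conical sets is announced there.

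\subsection{Main results}
Extend $f$ by zero outside $\Gamma$. For $t\ge0$ let
\[
\psi(t)=\inf\{s\mid f(s,-t,\dots,-t)\ge1\}\in(0,\infty].
\]
This function is non-decreasing. In place of $\lambda^*\notin\overline\Gamma$ we use the following condition of Keller--Osserman type:
\begin{equation}\label{K}
\int_1^\infty\exp\Big(\int_0^t\frac{ds}{s+\psi(s)}\Big)\frac{dt}{t^{3/2}}<\infty. \tag{K}
\end{equation}
If $\Gamma$ lies in a cone as in Theorem C, then $\psi(t)\ge\mu t$ for some $\mu>1$, and \eqref{K} holds.

Our second condition compares the derivatives of $f$ at two eigenvalues that are positive and nearly equal:
\begin{equation}\label{E}
\begin{cases}
\text{for each compact }\mathcal I\subset f(\Gamma)\text{ and }b>0\text{ there is }\epsi_0\in(0,1)\text{ such that}\\
f_j\ge\epsi_0f_i\text{ a.e. on }\{f(\lambda)\in \mathcal I,\ \lambda_i\ge b,\ |\lambda_j-\lambda_i|\le\epsi_0\lambda_i\},\text{ for all }i,j.
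\end{cases}\tag{E}
\end{equation}
On bounded sets of $\lambda$ this follows from \eqref{f}.

\begin{theorem}\label{main}
For $n\ge2$ and $p\ge0$, let $(f,\Gamma)$ satisfy \eqref{G}, \eqref{f} and \eqref{K}. Let $v$ be a continuous viscosity solution of \eqref{eq} in $\bR^n$. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ is convex and $f$ is concave in $\Gamma$;
\item $f$ satisfies \eqref{E};
\item $v\in C^{1,1}_{loc}(\bR^n)$.
\end{enumerate}
Then $p=0$, and $v$ has the form \eqref{bubble} with $f(2b^2a^{-2}\vec e)=1$.
\end{theorem}

\begin{remark}\label{nec}
Condition \eqref{K} is necessary for every single equation. If $(f,\Gamma)$ satisfies \eqref{G} and \eqref{f} but not \eqref{K}, then $f(\lambda(A[v]))=1$ has an entire $C^2$ solution depending only on $x_1$. See \S\ref{sec-nec}.
\end{remark}

\begin{corollary}
Let $(f,\Gamma)$ satisfy \eqref{G} and \eqref{f}, and let $p=0$. All entire $C^{1,1}_{loc}$ solutions of \eqref{eq} are bubbles if and only if \eqref{K} holds. Under (a) or (b), the same is true of all entire continuous viscosity solutions.
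\end{corollary}

One would like to delete (a)--(c) from Theorem \ref{main}. This is impossible, even for the equations of Theorem A.

\begin{theorem}\label{counter}
Let $n\ge7$ be odd. There exist $f\in C^\infty(\Gamma_1)$, with $(f,\Gamma_1)$ satisfying \eqref{f} and \eqref{K}, and a locally Lipschitz viscosity solution of $f(\lambda(A[v]))=1$ in $\bR^n$ that is not a bubble. It extends to a Lipschitz viscosity solution on $\bS^n$.
\end{theorem}

Thus the first question has a negative answer under the structural conditions of \cite{LNW}, and the approximability assumption in Theorem B cannot be removed. We do not know whether there are counterexamples of class $C^1$, or in the remaining dimensions $n\ge3$.

The proof of Theorem \ref{main} includes a local regularity result, which does not need \eqref{K}.

\begin{theorem}\label{reg}
For $n\ge2$ and $p\ge0$, let $(f,\Gamma)$ satisfy \eqref{G} and \eqref{f}, and let $v$ be a continuous viscosity solution of \eqref{eq} in an open set. Then $v\in C^{1,1}_{loc}$ under (a), and $v\in C^{0,1}_{loc}$ under (b).
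\end{theorem}

\subsection{Examples}
Here ``solution'' means entire continuous viscosity solution.

\begin{example}
A convex $\Gamma$ satisfying \eqref{G} lies in $\Gamma_1$, by averaging over permutations. Then $\psi(t)\ge(n-1)t$, so \eqref{K} is automatic in case (a) when $n\ge3$. In particular, for $n\ge3$ and $1\le k\le n$, every solution of $\sigma_k(\lambda(A[v]))=1$, $\lambda(A[v])\in\Gamma_k$, is a bubble.
\end{example}

\begin{example}
For $n=2$ the set in \eqref{E}, with $\epsi_0\le1/2$, lies in a fixed compact subset of $\Gamma$, because $f(t\vec e)\to\sup f$ as $t\to\infty$. Hence \eqref{E} always holds. In dimension two, all solutions of $f(\lambda(A[v]))=1$ are bubbles if and only if \eqref{K} holds.
\end{example}

\begin{example}
For $n\ge2$ and $0<c<n\pi/2$, every solution of $\sum_i\arctan\lambda_i(A[v])=c$ is a bubble. Here $f=c^{-1}\sum_i\arctan\lambda_i$ on $\Gamma=\{f>0\}$ satisfies \eqref{E}, and $\psi(t)=\infty$ for large $t$.
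\end{example}

\begin{example}
Every uniformly elliptic $f$ satisfies \eqref{E}. Given $\gamma\ge0$, let $\psi(t)=1+t+\gamma t/\log(e+t)$. Define $\vartheta(s)=s$ for $s\le1$ and $\vartheta(\psi(t))=1+(n-1)t$. Then $f=\sum_i\vartheta(\lambda_i)$ is uniformly elliptic on $\Gamma=\{f>0\}$, and $\psi$ is its associated function. All solutions of $f(\lambda(A[v]))=1$ are bubbles if and only if $\gamma>4$. No cone allowed in Theorem C contains the level set $\{f=1\}$.
\end{example}

\subsection{Ideas of the proofs}
We do not compare $v$ with one Kelvin transform at a time. We maximize a single two-point function $Z(x,y)$, which tests all spheres of a given hyperbolic radius in a large ball at once. If the maximum is attained, then $v$ and one of its Kelvin transforms touch, and they satisfy an additional quadratic inequality in two variables. This keeps the matrices in the theorem on sums bounded, so local ellipticity suffices for a strong comparison principle.

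In place of the Hopf lemma, we show that the supremum of $Z$ cannot be reached only on the diagonal $x=y$. Near the diagonal the matrices are unbounded. However, only eigenvalues close to one positive number can be ordered the wrong way, and another eigenvalue gains much more near that same number. This is where \eqref{E} is used. Condition \eqref{K} enters only through a radial barrier at infinity.

Several ingredients are borrowed. Doubling and tripling variables to prove regularity is the method of Ishii and Lions \cite{IL}; see \cite{An} for two-point functions in geometry. The positive term in \S\ref{sec-conc} is the one behind the a priori $C^2$ estimate of Guan and Wang \cite{GW}. Once the barrier is available, the singularity is removed as in \cite{CLN,CLL}. For the light cone description of conformal metrics see \cite{EGM}. The solution in Theorem \ref{counter} is constant on the leaves of an isoparametric foliation of Nomizu \cite{No}. Isoparametric functions were used to construct singular solutions of uniformly elliptic equations by Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV}; see also \cite{Chu}.

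\subsection{Organization of the paper}
Section \ref{sec-pre} fixes notation and proves two lemmas on eigenvalues. Theorem \ref{reg} is proved in \S\ref{sec-reg}. The point at infinity is treated in \S\ref{sec-sing}. Theorem \ref{main} and Remark \ref{nec} are proved in \S\ref{sec-main}, and Theorem \ref{counter} in \S\ref{sec-counter}.

\section{Preliminaries}\label{sec-pre}

We identify a symmetric matrix $P$ with its quadratic form $P(\xi)$, and denote its eigenvalues by $P_1\ge\dots\ge P_n$. For $\xi=(\xi_1,\xi')$ we write $\bar\xi=(-\xi_1,\xi')$.

\subsection{Viscosity solutions and the theorem on sums}
The extended function $f$ is continuous and non-decreasing on $\bR^n$, and $f(\Gamma)=(0,\sup f)$. Put $F(P)=f(\lambda(P))$.

\begin{definition}
A lower (upper) semi-continuous function $v$ is a viscosity supersolution (subsolution) of \eqref{eq} if $F(A[\varphi])\ge e^{-pv}$ (respectively $\le e^{-pv}$) wherever a $C^2$ function $\varphi$ touches $v$ from below (above). A viscosity solution is both.
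\end{definition}

By continuity, these inequalities hold on the closed semijets $\bar J^{2,\mp}v$. A $C^{1,1}$ function solving \eqref{eq} almost everywhere is a viscosity solution; see \cite{LNW}. Every solution satisfies
\begin{equation}\label{range}
e^{-pv}\in f(\Gamma).
\end{equation}
Indeed, $e^{-pv}<\sup f$ on the dense set of points where $v$ can be touched from below. This settles $p=0$. If $p>0$, a point where $e^{-pv}=\sup f$ would be a minimum point of $v$, and so would belong to that set.

We also use the round metric of $\bS^n$ and the hyperbolic metric of a ball as background metrics $g_0$. Let $k_0\in\{0,\pm1\}$ be the curvature of $g_0$, and write $e^{2v}|dx|^2=e^{2U}g_0=w^{-2}g_0$. In a $g_0$-orthonormal frame, $A[v]$ is
\begin{equation}\label{A}
e^{-2U}\Big(-\nabla^2U+\nabla U\otimes\nabla U+\frac{k_0-|\nabla U|^2}2I\Big)
=w\nabla^2w+\frac{k_0w^2-|\nabla w|^2}2I .
\end{equation}
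When a jet at a point $x$ has been specified, $A_x$ denotes \eqref{A} evaluated on that jet.

We use the theorem on sums \cite[Theorem 3.2]{CIL}. Let $\phi_i$ be upper semi-continuous, let $\Psi\in C^2$, and suppose that $\sum_i\phi_i(x_i)-\Psi(x_1,\dots,x_m)$ has a local maximum. Let $\mathcal A=\nabla^2\Psi$ at that point. Then for each $\iota>0$ there are $X_i$ with $(\nabla_{x_i}\Psi,X_i)\in\bar J^{2,+}\phi_i(x_i)$ and
\begin{equation}\label{sums}
-(\iota^{-1}+\|\mathcal A\|)I\le\operatorname{diag}(X_1,\dots,X_m)\le\mathcal A+\iota\mathcal A^2 .
\end{equation}
On a manifold we apply this in normal coordinates centered at the points $x_i$.

For a ball $B_R$ we use throughout the notation
\[
q=\frac{R^2-|x|^2}{2R},\qquad h=qe^v .
\]
Let $d=d(x,y)$ be the distance of the hyperbolic metric $g_0=q^{-2}|dx|^2$ on $B_R$. Then $e^{2v}|dx|^2=h^2g_0$, and $\log q$ is $1$-Lipschitz for $d$. For $x\ne y$, identify the tangent spaces by parallel transport, with $e_1$ the direction from $y$ to $x$. Then
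\begin{equation}\label{dist}
\nabla d(\xi,\eta)=\xi_1-\eta_1,\qquad
\nabla^2d(\xi,\eta)=\frac{|\xi'-\eta'|^2}{\sinh d}+\tanh\frac d2\,(|\xi'|^2+|\eta'|^2).
\end{equation}

\subsection{Two lemmas on eigenvalues}
The first lemma lets a gain in one eigenvalue pay for losses in others.

\begin{lemma}\label{exchange}
Let $\lambda\ne\lambda'$, $f(\lambda)\ge s>0$ and $\epsi_0>0$. Let $\mathcal B$ be the coordinate box with opposite vertices $\lambda,\lambda'$. Suppose that for each $i$ with $\lambda_i'<\lambda_i$ there are an index $j=j(i)$ with $\lambda_j<\lambda'_j$ and a closed interval $J_i\subset[\lambda_j,\lambda_j']$ such that
\begin{enumerate}[label=(\roman*)]
\item $\epsi_0|J_i|\ge n(\lambda_i-\lambda_i')$;
\item $f_j\ge\epsi_0f_i$ a.e. near every $\mu\in\mathcal B$ with $f(\mu)=s$ and $\mu_j\in J_i$.
\end{enumerate}
Then $f(\lambda')>s$.
\end{lemma}

\begin{proof}
Join $\lambda$ to $\lambda'$ by the following polygonal path in $\mathcal B$. Raise the coordinates $\mu_j$ with $\lambda_j<\lambda_j'$ one after another, at unit speed. While $\mu_{j(i)}$ crosses $J_i$, lower $\mu_i$ at speed $(\lambda_i-\lambda_i')/|J_i|\le\epsi_0/n$. Near a point of the path where $f=s$, the derivative of $f$ in the direction of an adjacent segment is a.e. at least $f_j-\frac{n-1}nf_j\ge c>0$. So $f$ is strictly increasing along the path near each such point. Since it starts at a value $\ge s$, it ends above $s$.
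\end{proof}

The second lemma locates the gain. It requires no bound on the matrices.

\begin{lemma}\label{locate}
Let $\kappa,G,r>0$ satisfy $2n\pi\kappa+G\le r/4$. Let $P,Q$ be symmetric matrices with
\[
P(\xi+\tau e_1)+G\xi_1^2\le Q(\xi)+\kappa\tau^2\qquad\text{for all }\xi\in\bR^n,\ \tau\in\bR .
\]
Then for some $j$ the interval $[P_j,Q_j]\cap[-r,r]$ has length at least $G/(2n)$.
\end{lemma}

\begin{proof}
By scaling, assume $r=1$. Taking $\xi=0$ gives $P(e_1)\le\kappa$. For $0<s\le1/(2\kappa)$ define
\[
N^s(\xi)=\max_\tau\Big(P(\xi+\tau e_1)-\frac{\tau^2}s\Big),\quad\text{that is,}\quad
N^s=P+\frac{s\,Pe_1\otimes Pe_1}{1-sP(e_1)} .
\]
Then $P\le N^s\le Q-Ge_1\otimes e_1$ and $\frac d{ds}N^s=N^se_1\otimes N^se_1$. Hence
\[
\frac d{ds}\tr\arctan N^s=m(N^s),\qquad m(N):=\langle N^2(I+N^2)^{-1}e_1,e_1\rangle .
\]
The total increase of $\tr\arctan N^s$ is less than $n\pi$, so we can fix $s$ with $m(N^s)\le2n\pi\kappa$. Since $(I+N^2)^{-1}=\operatorname{Im}(N-iI)^{-1}$, the function $m$ is $1$-Lipschitz in the operator norm. Thus $m\le1/4$ on the segment $N^s+\rho e_1\otimes e_1$, $0\le\rho\le G$.

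Let $\chi'(t)=\big(1-\frac{2t^2}{1+t^2}\big)_+$. On this segment $\frac d{d\rho}\tr\chi\ge1-2m\ge1/2$. Therefore $\sum_j(\chi(Q_j)-\chi(P_j))\ge G/2$. The lemma follows because $0\le\chi'\le1$ and $\chi'$ is supported in $[-1,1]$.
\end{proof}

\section{Regularity of viscosity solutions}\label{sec-reg}

Theorem \ref{reg} is the combination of Propositions \ref{lip} and \ref{c11}.

\subsection{Lipschitz regularity}
\begin{proposition}\label{lip}
Under (a) or (b), continuous viscosity solutions of \eqref{eq} are locally Lipschitz.
\end{proposition}

\begin{proof}
Let $v$ be a solution near $\overline{B_R}$. By \eqref{range}, there is a compact interval $\mathcal I\subset f(\Gamma)$ containing $e^{-pv}(\overline{B_R})$ in its interior. A concave symmetric function has $f_j\ge f_i$ where $\lambda_j\le\lambda_i$. So in both cases there is $\epsi_0\in(0,1)$ with
\begin{equation}\label{E'}
f_j\ge\epsi_0f_i\quad\text{a.e. on }\{f\in\mathcal I,\ \lambda_i\ge1,\ (1-\epsi_0)\lambda_i\le\lambda_j\le\lambda_i\}.
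\end{equation}
We show that $h(x)-h(y)\le\omega(d(x,y))$ in $B_R$ for large $M$, first for $\omega(d)=M\sqrt d$ and then for $\omega(d)=M\int_0^d(1+s^{1/4})^{-1}ds$. In the second round we may use $v\in C^{1/2}(\overline{B_R})$, by the first round on a slightly larger ball.

\textbf{Step 1:} The matrix inequality. Suppose the bound fails along a sequence $M\to\infty$. Since $h\to0$ at $\p B_R$, the function $h(x)-h(y)-\omega(d)$ attains a positive maximum, at some $x\ne y$. There set
\[
\delta=\frac{h(x)}{h(y)}-1,\qquad \ell=\frac{\omega'}{h(y)},\qquad B=\frac{\delta\ell}d,\qquad\Lambda=-\frac{d\,\omega''}{\delta\,\omega'} .
\]
As $M\to\infty$ we have $d\to0$ and $\ell\to\infty$. Also $\delta\to0$, since $\log h$ is uniformly continuous for $d$. Moreover $\Lambda\to\infty$: in the first round $\Lambda=1/(2\delta)$, and in the second $\Lambda\ge d^{1/4}/(8\delta)$ with $\delta\le C\sqrt d$. Concavity of $\omega$ gives $\delta\ge\ell d$. Hence $B\ge\ell^2$ and $v(x)-v(y)\ge\log(1+\delta)-d>0$.

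By \eqref{sums} and \eqref{dist}, there are $(\omega'e_1,X)\in\bar J^{2,+}h(x)$ and $(\omega'e_1,Y)\in\bar J^{2,-}h(y)$ with
\[
X(\xi)-Y(\eta)\le\omega''(\xi_1-\eta_1)^2+\frac{\omega'}d|\xi'-\eta'|^2+\omega'd\,(|\xi|^2+|\eta|^2).
\]
Let $\lambda=\lambda(A_y)$ and $\lambda'=\lambda(A_x)$, in decreasing order, and let $s=e^{-pv(y)}$. Then
\begin{equation}\label{levels}
f(\lambda')\le s\le f(\lambda).
\end{equation}
In terms of $h$, the matrix \eqref{A} equals
$h^{-3}\big(-\nabla^2h+\frac2h\nabla h\otimes\nabla h-\frac{|\nabla h|^2+h^2}{2h}I\big)$. Put
\[
P=h(y)^2A_y,\qquad Q=(1+\delta)^3h(y)^2A_x,\qquad D=2\ell^2e_1\otimes e_1-\tfrac12(\ell^2+1)I .
\]
Then $P-D=-Y/h(y)$ and $Q-D=-X/h(y)+\frac{\delta\ell^2}{1+\delta}(\frac12I-2e_1\otimes e_1)-\frac\delta2I$. So for large $M$,
\begin{equation}\label{lipineq}
\begin{split}
(Q-D)(\xi)-(P-D)(\eta)\ge{}&\Lambda B(\xi_1-\eta_1)^2-\frac B\delta|\xi'-\eta'|^2\\
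&+\delta\ell^2\big(\tfrac13|\xi|^2-2\xi_1^2\big)-\delta|\eta|^2 .
\end{split}
\end{equation}

\textbf{Step 2:} The losses. Taking $\eta=\bar\xi$ and $\eta=(1+\delta)^2\bar\xi$ in \eqref{lipineq} gives
\[
Q_i\ge P_i+\tfrac14\delta\ell^2,\qquad Q_i\ge(1+\delta)^4P_i-C\delta B .
\]
If $\lambda_i'\le\lambda_i$, that is, $Q_i\le(1+\delta)^3P_i$, it follows that
\begin{equation}\label{loss}
\ell^2/16\le P_i\le CB,\qquad\lambda_i'\ge(1-3\delta)\lambda_i .
\end{equation}

\textbf{Step 3:} The gain. Fix such an $i$, and let $\gamma=\epsi_0P_i/(16n+8)$. The interval $[(1-\frac{\epsi_0}2)P_i,(1-\frac{\epsi_0}4)P_i]$ contains an interval $(\sigma-\gamma,\sigma+\gamma)$ free of eigenvalues of $P$ and $Q$. We claim that $Q$ has more eigenvalues above $\sigma$ than $P$.

Otherwise the two numbers are equal, and the dimensions of the negative spectral subspace of $Q-\sigma I$ and the positive spectral subspace of $P-\sigma I$ add up to $n$. Choose $\xi$ in the former and $\eta$ in the latter with $\xi'=\eta'$ and $|\xi|^2+|\eta|^2=1$. Then $Q(\xi)-P(\eta)\le\sigma(\xi_1^2-\eta_1^2)-\gamma$. By \eqref{lipineq} and \eqref{loss},
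\begin{align*}
\gamma&\le(\sigma-D(e_1))(\xi_1^2-\eta_1^2)-\Lambda B(\xi_1-\eta_1)^2+2\delta\ell^2\\
&\le\frac{(\sigma-D(e_1))^2}{2\Lambda B}+2\delta\ell^2\le C(\Lambda^{-1}+\delta)P_i .
\end{align*}
This is false for large $M$, which proves the claim.

Hence $P_j\le\sigma-\gamma$ and $Q_j\ge\sigma+\gamma$ for some $j$. For large $M$, the interval $J_i=h(y)^{-2}[\sigma-\gamma,\sigma]$ lies in $[\lambda_j,\lambda_j']$ and has length $\epsi_0\lambda_i/(16n+8)$. In particular $\lambda\ne\lambda'$. By \eqref{E'} and \eqref{loss}, Lemma \ref{exchange} applies for large $M$. It gives $f(\lambda')>s$, contrary to \eqref{levels}.
\end{proof}

\subsection{$C^{1,1}$ regularity for concave equations}\label{sec-conc}
\begin{proposition}\label{c11}
Under (a), locally Lipschitz viscosity solutions of \eqref{eq} are in $C^{1,1}_{loc}$.
\end{proposition}

\begin{proof}
Let $v$ be a solution near $\overline{B_{2R}}$, and let $w=e^{-v}$. Since $\Gamma\subset\Gamma_1$, the function $w$ is subharmonic. So it suffices to prove that $w$ is locally semiconcave. Let $\kappa(z)=\delta^{-2}(R^2-|z|^2)^{-2}$. We claim that for small $\delta>0$,
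\[
w(x)+w(y)-2w(z)\le\kappa(z)|x-y|^2\quad\text{if }x,y\in\overline{B_{2R}},\ z=\tfrac{x+y}2\in B_R .
\]
Below, constants are independent of $\delta$ and $j$. Note that $\kappa+|\nabla\kappa|+|\nabla^2\kappa|\le C\delta^2\kappa^2$.

Suppose the claim fails. Then
\[
\epsi_j=\max\Big\{\kappa(z)^{-1/2}\big(w(x)+w(y)-2w(z)-j|x+y-2z|^2\big)_+^{1/2}-|x-y|\Big\},
\]
taken over $x,y\in\overline{B_{2R}}$ and $z\in\overline{B_R}$, is bounded away from $0$ as $j\to\infty$. At a maximum point, $z\in B_R$, $|x-y|\le C\delta$ and $|x+y-2z|\le Cj^{-1/2}$. So for large $j$ the point is interior and $x\ne y$. With $\omega=(|x-y|+\epsi_j)^2$, the function
\[
w(x)+w(y)-2w(z)-j|x+y-2z|^2-\kappa(z)\omega
\]
has maximum $0$ there. Apply \eqref{sums} and evaluate on vectors $(\xi,\xi,\xi)$. We obtain closed upper jets $(\zeta_x,X)$, $(\zeta_y,Y)$ and a closed lower jet $(\zeta_z,Z)$ of $w$ with
\[
|\zeta_x-\zeta_y|=4\kappa\sqrt\omega,\qquad\zeta_x+\zeta_y-2\zeta_z=\omega\nabla\kappa,\qquad X+Y-2Z\le C\delta^2\kappa^2\omega I .
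\]
The gradients are bounded, as $w$ is Lipschitz, and $\zeta_x+\zeta_y=4j(x+y-2z)$. Hence $j|x+y-2z|^2\to0$. Write $w_x=w(x)$, and so on. For large $j$,
\[
\kappa\omega\le m:=w_x+w_y-2w_z\le2\kappa\omega,\qquad|w_x-w_z|+|w_y-w_z|\le C\sqrt\omega .
\]
Consequently, for small $\delta$,
\[
\frac{|\zeta_x|^2}{w_x}+\frac{|\zeta_y|^2}{w_y}
=\frac{|\zeta_x+\zeta_y|^2}{w_x+w_y}+\frac{|w_y\zeta_x-w_x\zeta_y|^2}{w_xw_y(w_x+w_y)}
\ge\frac{2|\zeta_z|^2}{w_z}+c\kappa^2\omega .
\]
Let $\alpha_x=w_z/(2w_x)$, $\alpha_y=w_z/(2w_y)$ and $\alpha_0=1-\alpha_x-\alpha_y$. Then $\alpha_0=m/(2w_z)+O(\omega)$ is positive and comparable to $\kappa\omega$. By \eqref{A},
\[
A_z\ge\alpha_xA_x+\alpha_yA_y+\alpha_0\,c\kappa I .
\]
Since $F$ is concave on the convex set $\{\lambda(P)\in\Gamma\}$, we get $w_z^p\ge\alpha_xw_x^p+\alpha_yw_y^p+\alpha_0f(c\kappa\vec e)$. By Taylor's formula,
\[
\alpha_x(w_x^p-w_z^p)+\alpha_y(w_y^p-w_z^p)=\tfrac p2w_z^{p-1}m+O(\omega)\ge-C\omega .
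\]
Thus $f(c\kappa\vec e)\le w_z^p+C/\kappa$. For small $\delta$ this contradicts \eqref{range}, because $\kappa\ge c\delta^{-2}$ and $f(t\vec e)\to\sup f$.
\end{proof}

\section{On the singularity at infinity}\label{sec-sing}

Identify $\bR^n\cup\{\infty\}$ with $\bS^n$ by stereographic projection. Write $e^{2v}|dx|^2=e^{2U}g_{\bS^n}$, and set $U(\infty)=\liminf_{x\to\infty}U(x)$.

\begin{proposition}\label{sing}
Assume \eqref{K}, and let $v$ be a continuous viscosity solution of \eqref{eq} in $\bR^n$. Then $U(\infty)\in(-\infty,\infty]$. If a $C^2$ function touches $U$ from below at $\infty$, then $p=0$ and its jet satisfies $F(A_\infty)\ge1$.
\end{proposition}

\begin{proof}
For $a\in\bR^n$ let $w(x)=w_a(x)=|x|^2e^{-v(a+x/|x|^2)}$. By M\"obius invariance, if $\phi$ touches $w$ from above at $x\ne0$, then
\begin{equation}\label{kelvin}
F\big(\phi\nabla^2\phi-\tfrac12|\nabla\phi|^2I\big)\ge\big(w(x)/|x|^2\big)^p .
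\end{equation}

\textbf{Step 1:} We prove that for all $\rho>0$,
\begin{equation}\label{mp}
\sup_{B_\rho\setminus\{0\}}w\le M_\rho:=\max\big\{\rho^2,\ \max_{\p B_\rho}w\big\}.
\end{equation}
There is an increasing $C^1$ bijection $\Phi$ of $(0,\infty)$ with
\[
\frac{\Phi'(t)}{\Phi(t)}>\frac1{t+\psi(t)},\qquad\int_1^\infty\Phi(t)\,t^{-3/2}dt<\infty .
\]
To construct $\Phi'/\Phi$, take a continuous strict majorant of the bounded monotone function $1/(t+\psi)$ that differs from it by an integrable function. Add a continuous non-negative function that equals $1/t$ near $0$ and vanishes for $t\ge1$. If $1/(t+\psi)$ is integrable, add $1/(4t)$ as well. The required convergence follows from \eqref{K}.

Let $T=\Phi^{-1}$. By Fubini's theorem, $\int^\infty T(s)^{-1/2}ds=\int^\infty\Phi'(t)t^{-1/2}dt<\infty$. For $\epsi,M>0$ and $r=|x|\le\rho$, define $\phi_M=rW$ by
\[
\log\frac\rho r=\int_{M/\rho}^W\frac{ds}{\sqrt{s^2+2T(\epsi s)}} .
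\]
The integral converges at infinity, so $\phi_M$ blows up at a radius $r_M>0$, which increases with $M$. Put $\phi_M=\infty$ for $r\le r_M$. Then $\phi_M$ is continuous in $(M,r)$ with values in $(0,\infty]$, and $\phi_M(\rho)=M$. With $t=T(\epsi W)$ we have $\phi_M'=W-\sqrt{W^2+2t}<0$. The tangential and radial eigenvalues of the matrix in \eqref{kelvin} are
\[
\frac{\phi_M\phi_M'}r-\frac{\phi_M'^2}2=-t,\qquad
\phi_M\phi_M''-\frac{\phi_M'^2}2=\frac{\Phi(t)}{\Phi'(t)}-t<\psi(t).
\]
So the left side of \eqref{kelvin} is less than $1$. For $M>M_\rho$, it follows that $\phi_M$ cannot touch $w$ from above in $\{0<|x|\le\rho\}$.

For large $M$ we have $\phi_M>w$. Decreasing $M$, we find $\phi_M>w$ for all $M>M_\rho$. As $\epsi\to0$, $\phi_M\to M$ pointwise. This proves \eqref{mp}, and hence $U(\infty)>-\infty$.

\textbf{Step 2:} We argue as in \cite{CLN,CLL}. A function touching $U$ from below at $\infty$ corresponds to $\phi\in C^2$ with $\phi\ge w$ near $0$ and $\phi(0)=w(0):=\limsup_{x\to0}w>0$. We have $w_a=(1+2a\cdot x+|a|^2|x|^2)\,w_0\circ\varphi$ for a M\"obius map $\varphi(x)=x+O(|x|^2)$. So we can choose $a$ such that $\nabla\phi(0)=0$. Adding $|x|^4$ to $\phi$, we may assume $\phi-w\ge|x|^4$.

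By \eqref{mp} there are non-zero $x_j\to0$ with $w(x_j)\ge w(0)$, and we may assume $x_j/|x_j|\to e$. For $\epsi>0$, the function $w-\phi+\epsi e\cdot x$ is positive at $x_j$ for large $j$. Its maximum over a small fixed closed ball is therefore attained at some $y_\epsi\ne0$. As $\epsi\to0$ we have $y_\epsi\to0$ and $w(y_\epsi)\to w(0)$. Apply \eqref{kelvin} at $y_\epsi$. The left side tends to $F(A_\infty)$. The right side equals $1$ if $p=0$, and tends to infinity if $p>0$.
\end{proof}

\section{Liouville-type theorem for continuous solutions}\label{sec-main}

In \S\S\ref{sec-Z}--\ref{sec-proof}, $v$ is as in Theorem \ref{main}. By Theorem \ref{reg}, $v$ is locally Lipschitz, and (b) or (c) holds.

\subsection{A two-point function}\label{sec-Z}
For $R>0$ and $x\ne y$ define
\[
Z(x,y)=\frac{h(x)-h(y)}{t(x,y)},\qquad t(x,y)=|x-y|\,e^{(v(x)+v(y))/2},
\]
where $h=qe^v$ is now considered on all of $\bR^n$.

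Equip $\bR^{n+2}$ with the Lorentz product $\langle\zeta,\zeta\rangle=-\zeta_0^2+\zeta_1^2+\dots+\zeta_{n+1}^2$. Regarding $x$ as a point of $\bS^n$, let $\mathbf X(x)=e^{U(x)}(1,x)$. With $\zeta=\mathbf X(x)-\mathbf X(y)$ we have
\[
t^2=\langle\zeta,\zeta\rangle,\qquad
h=e^U\Big(\frac{R-R^{-1}}2-\frac{R+R^{-1}}2x_{n+1}\Big)=\langle\mathbf q,\mathbf X\rangle,
\]
for a constant vector $\mathbf q$ with $\langle\mathbf q,\mathbf q\rangle=1$. These formulas define $h$, $t$ and $Z$ at $\infty$ as well, if $U(\infty)<\infty$. An orthochronous Lorentz transformation of $\mathbf X$ amounts to a M\"obius transformation of the metric.

Call a pair $(x,y)$ \emph{admissible} if $U(x),U(y)<\infty$ and $h(x)>|h(y)|$. Then $x\in B_R$. Let $\Theta$ be the supremum of $Z$ over admissible pairs. Since $0\notin\Gamma$, $v$ is not constant. A pair with $v(x)>v(y)$ is admissible for large $R$, and $Z(x,y)\to\infty$ as $R\to\infty$. We fix $R$ so that $\Theta>1$.

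For any pair, the vector $\mathbf z=\mathbf q-Z\zeta/t$ satisfies
\begin{equation}\label{z}
\langle\mathbf z,\zeta\rangle=0,\qquad\langle\mathbf z,\mathbf z\rangle=1-Z^2,\qquad
\langle\mathbf z,\mathbf X(x)\rangle=\tfrac12\big(h(x)+h(y)\big).
\end{equation}

\begin{lemma}\label{Zlem}
\begin{enumerate}[label=(\roman*)]
\item If $(x,y)$ is admissible, $y\ne\infty$ and $Z(x,y)>1$, then $v(x)>v(y)$.
\item If $x_j,y_j\to x\in\overline{B_R}$, then $\limsup Z(x_j,y_j)\le1+Cq(x)$.
\item If a maximizing sequence converges in $\bS^n\times\bS^n$ to $(x,y)$ with $x\ne y$, then $(x,y)$ is admissible and $Z(x,y)=\Theta$.
\end{enumerate}
In particular $\Theta<\infty$.
\end{lemma}

\begin{proof}
Regard $U(y)$ as a free parameter. Then $\p Z/\p U(y)=-(h(x)+h(y))/(2t)$. So lowering $U(y)$ preserves admissibility and increases $Z$.

For (i), suppose $v(y)\ge v(x)$ and lower $v(y)$ to $v(x)$. We obtain $q(x)+q(y)>0$, that is, $|x|^2+|y|^2<2R^2$, and
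\[
Z\le\frac{q(x)-q(y)}{|x-y|}\le\frac{|x|+|y|}{2R}<1 .
\]
Part (ii) holds because $v$ is locally Lipschitz and $|\nabla q|\le1$ on $\overline{B_R}$.

In (iii), admissibility bounds $U(y_j)$ from above, even if $y=\infty$. So we may assume $U(y_j)\to U^*\in[U(y),\infty)$. With $U^*$ in place of $U(y)$, we have $Z=\Theta$ and $h(x)\ge|h(y)|$. Here $h(x)\ne h(y)$ since $Z>0$. Also $h(x)\ne-h(y)$ by \eqref{z}, since a timelike vector is not orthogonal to a non-zero null vector. Now lower $U^*$ to $U(y)$.
\end{proof}

\subsection{A substitute for the Hopf lemma}
\begin{proposition}\label{attain}
The supremum $\Theta$ is attained at an admissible pair.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{Zlem}, every maximizing sequence subconverges to some $(x_*,x_*)$, with $x_*$ in a fixed compact set $\mathcal K\subset B_R$. Let $V=\log h$ in $B_R$. Since $2\sinh(d/2)=|x-y|/\sqrt{q(x)q(y)}$,
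\[
Z(x,y)=\frac{\sinh\big((V(x)-V(y))/2\big)}{\sinh(d/2)}\qquad\text{for }x,y\in B_R .
\]

\textbf{Step 1:} A perturbation. Fix a large $M$, to be chosen in Step 3. For $1<\theta<\Theta$ let $\omega_\theta(d)=2\operatorname{arsinh}(\theta\sinh\frac d2)$ and
\[
\epsi=\sup\Big\{\frac{V(x)-V(y)-\omega_\theta(d)}{2-Md^2}\ \Big|\ x,y\in B_R,\ Md^2\le1\Big\}.
\]
The numerator is positive exactly when $Z>\theta$, so $\epsi>0$. By Lemma \ref{Zlem}(ii), the pairs in question with $Z>\theta$ stay away from $\p B_R$. So the supremum is attained, at some $x\ne y$.

Let $\theta\uparrow\Theta$. These pairs form a maximizing sequence, so along a subsequence $x,y\to x_*\in\mathcal K$. Moreover
\[
\epsi\le\omega_\Theta(d)-\omega_\theta(d)=o(d).
\]
From now on $o(\cdot)$ refers to this limit with $M$ fixed, and constants $C$, $C_0$ are independent of $M$.

With $\omega=\omega_\theta+\epsi(2-Md^2)$, the function $V(x)-V(y)-\omega(d)$ has a local maximum $0$ at our pair. By \eqref{sums}, there are $(\omega'e_1,X)\in\bar J^{2,+}V(x)$ and $(\omega'e_1,Y)\in\bar J^{2,-}V(y)$ with
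\[
X(\xi)-Y(\eta)\le\omega''(\xi_1-\eta_1)^2+\omega'\,\nabla^2d(\xi,\eta)+o(\epsi)(|\xi|^2+|\eta|^2).
\]
Let $\lambda=\lambda(A_y)$ and $\lambda'=\lambda(A_x)$, in decreasing order, and let $s=e^{-pv(y)}$. By Lemma \ref{Zlem}(i),
\begin{equation}\label{levels2}
f(\lambda')\le s\le f(\lambda).
\end{equation}

\textbf{Step 2:} The matrix inequality. Put
\[
L=\omega_\theta',\qquad\beta=\tfrac12(L^2-1),\qquad T=\tanh(\omega_\theta/2),\qquad E=e^{\omega_\theta/2}.
\]
Then $L=T\coth\frac d2$, $\omega_\theta''=-\beta T$ and $\beta\to\beta_*:=\frac12(\Theta^2-1)>0$. We have $\omega''=-\beta T-2M\epsi$, $0\le L-\omega'=o(\epsi)$ and $\nabla^2d\ge0$. So \eqref{A} gives
\[
h(x)^2A_x(\xi)-h(y)^2A_y(\eta)\ge2M\epsi(\xi_1-\eta_1)^2+\mathcal R-o(\epsi)(|\xi|^2+|\eta|^2),
\]
where
\begin{align*}
\mathcal R&=\beta T(\xi_1-\eta_1)^2+\beta(\xi_1^2-\eta_1^2)-L\,\nabla^2d(\xi,\eta)-(\beta+1)(|\xi'|^2-|\eta'|^2)\\
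&=\beta\big(E^2|\xi|^2-E^{-2}|\eta|^2\big)-\beta T(E\xi_1+E^{-1}\eta_1)^2-\frac L{\sinh d}|E\xi'-E^{-1}\eta'|^2 .
\end{align*}
The second equality follows by comparing coefficients, using
\[
E^2=\frac{1+T}{1-T},\qquad 2L\coth d=\frac{L^2}T+T,\qquad\frac{2L}{\sinh d}=\frac{L^2}T-T .
\]
Replace $(\xi,\eta)$ by $(e^{-\omega/2}\xi,e^{\omega/2}\bar\eta)$, and let $\rho=h(x)h(y)$. Recall that $e^\omega=h(x)/h(y)$, $0\le\omega-\omega_\theta\le2\epsi$, $T\le Cd$ and $M\epsi=o(d)$. We obtain $C_0$ such that the forms
\[
Q(\xi)=\rho A_x(\xi)-(\beta-C_0\epsi)|\xi|^2,\qquad P(\eta)=\rho A_y(\bar\eta)-(\beta+C_0\epsi)|\eta|^2
\]
satisfy, for $\theta$ close to $\Theta$,
\begin{equation}\label{hopf}
Q(\xi)-P(\eta)\ge M\epsi\,\xi_1^2-C_0d\,(\xi_1-\eta_1)^2-\frac{C_0}d|\xi'-\eta'|^2 .
\end{equation}
Their eigenvalues are given by $\rho\lambda_i'=\beta+Q_i-C_0\epsi$ and $\rho\lambda_i=\beta+P_i+C_0\epsi$.

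\textbf{Step 3:} Losses and gain. Taking $\eta=(1+\alpha)\xi$ in \eqref{hopf} gives
\[
Q_i\ge(1+\alpha)^2P_i-C_0\alpha^2/d .
\]
Suppose $\lambda_i'<\lambda_i$, that is, $Q_i<P_i+2C_0\epsi$. The choices $\alpha=0$ and $\alpha=\pm\sqrt{\epsi d}$ yield $Q_i\ge P_i$ and $|P_i|\le3C_0\sqrt{\epsi/d}$. Hence
\begin{equation}\label{loss2}
\rho(\lambda_i-\lambda_i')\le2C_0\epsi,\qquad\rho\lambda_i=\beta_*+o(1).
\end{equation}

We now choose $\epsi_0$, independently of $M$. In case (b), take it from \eqref{E} with $b=\beta_*/(2\max_{B_R}h^2)$ and with $\mathcal I$ containing $e^{-pv}(\overline{B_R})$ in its interior. In case (c), we have $X\ge-CI$ and $Y\le CI$, so $\lambda_i'\le C$ and $\lambda_i\ge-C$ for all $i$. Since $Q_i\ge P_i$, both $\lambda$ and $\lambda'$ are bounded. By \eqref{f} there is then $\epsi_0$ such that $f_j\ge\epsi_0f_i$ a.e. near $\mathcal B\cap\{f=s\}$ for all $i,j$, where $\mathcal B$ is the box in Lemma \ref{exchange}.

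Let $r=\epsi_0\beta_*/2$. By \eqref{hopf} with $\xi'=\eta'$, Lemma \ref{locate} applies with $\kappa=C_0d$ and $G=M\epsi$ when $\theta$ is close to $\Theta$. It gives $j$ such that
\[
J=[\lambda_j,\lambda_j']\cap\rho^{-1}[\beta-r,\beta+r]\quad\text{satisfies}\quad\rho|J|\ge\Big(\frac M{2n}-2C_0\Big)\epsi .
\]
Choose $M$ with $\epsi_0(\frac M{2n}-2C_0)\ge2nC_0$. By \eqref{loss2}, the hypotheses of Lemma \ref{exchange} hold with $j(i)=j$ and $J_i=J$. Thus $f(\lambda')>s$, contrary to \eqref{levels2}.
\end{proof}

\subsection{A strong comparison principle}
In this subsection $d$ is the distance on $\bS^n$. Only \eqref{G} and \eqref{f} are used.

\begin{lemma}\label{scp}
Let $\mathcal O\subset\bS^n$ be a small ball, and let $s,K>0$. Let $U_1$ be a continuous subsolution and $U_2$ a real-valued lower semi-continuous supersolution of $F(A)=s$ in $\mathcal O$, with $A$ given by \eqref{A}. Suppose that
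\[
U_1(x)-U_2(y)\le Kd(x,y)^2\qquad\text{for all }x,y\in\mathcal O .
\]
If $U_1=U_2$ at some point, then $U_1$ and $U_2$ equal the same constant.
\end{lemma}

\begin{proof}
It suffices to prove $U_1\equiv U_2$, since then $|U_1(x)-U_1(y)|\le Kd^2$. Otherwise there is a ball $B_\rho(a)\Subset\mathcal O$ whose closure meets $\{U_1=U_2\}$ at exactly one point $x_0\in\p B_\rho(a)$. Let $\chi=\alpha^{-1}(e^{\alpha(\rho-d(\cdot,a))}-1)$, with $\alpha$ large. Then $\nabla^2\chi(x_0)\ge\alpha\,\nu\otimes\nu-CI$ for a unit vector $\nu$. Here and below, $c$ and $C$ are independent of $\alpha$.

Over $x,y$ in a small closed ball about $x_0$, maximize
\[
U_1(x)+\epsi\chi(x)-U_2(y)-2Kd(x,y)^2 .
\]
The maximum is non-negative. So at a maximum point,
\[
Kd^2\le\epsi\chi(x),\qquad|U_1(x)-U_2(y)|\le\epsi\chi(x).
\]
As $\epsi\to0$, any limit point lies on the diagonal, in $\{\chi\ge0\}\cap\{U_1=U_2\}$. Hence $x,y\to x_0$, and both $d^2$ and $U_1(x)-U_2(y)$ are $o(\epsi)$.

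Identify the tangent spaces by parallel transport. The Hessian $\mathcal A$ of $2Kd^2$ is bounded, and it maps $(\xi,\xi)$ to a vector of length $O(d^2)|\xi|$. By \eqref{sums} with $\iota=1$, there are $(\zeta,X)\in\bar J^{2,+}(U_1+\epsi\chi)(x)$ and $(\zeta,Y)\in\bar J^{2,-}U_2(y)$ with
\[
|\zeta|=4Kd,\qquad|X|+|Y|\le C,\qquad X\le Y+o(\epsi)I .
\]
By \eqref{A}, $|A_y|\le C$ and $A_x\ge A_y+\epsi(c\alpha\,\nu\otimes\nu-CI)$ for small $\epsi$. Since $F(A_y)\ge s$, the point $\lambda(A_y)$ lies in a compact subset of $\Gamma$ independent of $\alpha$. So \eqref{f} gives $F(A_x)\ge s+\epsi(c\alpha-C)$. For large $\alpha$ this contradicts $F(A_x)\le s$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec-proof}
By Proposition \ref{attain}, $\Theta=Z(x^0,y^0)$ for an admissible pair. By \eqref{z}, the corresponding $\mathbf z$ is timelike and orthogonal to $\zeta$, and $\langle\mathbf z,\mathbf X\rangle>0$. After an orthochronous Lorentz transformation we may assume $\zeta=te_1$ and $\langle\mathbf z,\mathbf X\rangle=\mu e^U$, where $\mu=\sqrt{\Theta^2-1}$. In the new coordinates on $\bS^n$,
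\[
h=(\mu+\Theta x_1)e^U,\qquad y^0=\overline{x^0},\qquad U(x^0)=U(y^0),\qquad x^0\in\bS^n_+:=\{x_1>0\},
\]
where the bar is the reflection in $\{x_1=0\}$. The function $v$ and the point $\infty$ are carried along. Note that $\infty\notin\bS^n_+$, because $\mu+\Theta x_1$ is positive only on $B_R$.

We claim that for $x,y\in\bS^n_+$ with $|x-y|<2\mu/\Theta$,
\begin{equation}\label{sep}
1-e^{U(\bar y)-U(x)}\le\frac{\Theta\,|x-y|^2}{2\mu\,x_1y_1^2}.
\end{equation}
We may assume $U(\bar y)<U(x)$. Then $(x,\bar y)$ is admissible. Write $\mathbf X(x)-\mathbf X(\bar y)=(\zeta_0,\zeta_1,\zeta')$. Then $\zeta_0>0$, $\zeta_1\ge e^{U(x)}x_1$, and by the Cauchy--Schwarz inequality
\[
|\zeta'|^2\le\Big(e^{U(x)}|x-y|+\zeta_0\sqrt{1-y_1^2}\Big)^2\le\frac{e^{2U(x)}|x-y|^2}{y_1^2}+\zeta_0^2 .
\]
The inequality $Z(x,\bar y)\le\Theta$ gives
\[
\mu\zeta_0\le\Theta\Big(\sqrt{\zeta_1^2+|\zeta'|^2-\zeta_0^2}-\zeta_1\Big)\le\Theta\,\frac{|\zeta'|^2-\zeta_0^2}{2\zeta_1},
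\]
and \eqref{sep} follows. Thus $U_1(x)=U(x)$ and $U_2(x)=U(\bar x)$ satisfy the quadratic inequality of Lemma \ref{scp} locally in $\bS^n_+$.

Suppose $p>0$. By \eqref{sep}, a $C^2$ function touches $U$ from below at $y^0$. So $y^0\ne\infty$ by Proposition \ref{sing}, and $v(x^0)>v(y^0)$ by Lemma \ref{Zlem}(i). Apply Lemma \ref{scp} near $x^0$, with $e^{-pv(x^0)}<s<e^{-pv(y^0)}$. It shows that $U$ equals the same constant near $x^0$ and near $y^0$. The equation then gives $e^{-pv(x^0)}=e^{-pv(y^0)}$, a contradiction.

Hence $p=0$, and $U$ is a supersolution on all of $\bS^n$ by Proposition \ref{sing}. The set $\{U_1=U_2\}\subset\bS^n_+$ contains $x^0$. It is relatively closed, since $U_2-U_1$ is non-negative and lower semi-continuous. By Lemma \ref{scp} it is open, and $U$ is locally constant on it. So $U$ is constant off the equator, and by continuity everywhere. Thus $e^{2v}|dx|^2$ is a M\"obius image of a multiple of the round metric, which is \eqref{bubble}. The equation gives $f(2b^2a^{-2}\vec e)=1$. \qed

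\subsection{The solutions in Remark \ref{nec}}\label{sec-nec}
Suppose \eqref{K} fails. Then $\psi$ is finite on $[0,\infty)$, since otherwise the exponential in \eqref{K} is bounded. By \eqref{f}, $\psi$ is continuous and $f(\psi(t),-t,\dots,-t)=1$. For $t\ge0$ set
\[
w=\Phi_0(t):=\exp\int_0^t\frac{ds}{s+\psi(s)},\qquad x_1=\int_0^t\frac{\Phi_0'(s)}{\sqrt{2s}}\,ds .
\]
By Fubini's theorem and the failure of \eqref{K}, $x_1\to\infty$ as $t\to\infty$. So $w$ is a function of $x_1\in[0,\infty)$, with $w'=\sqrt{2t}$ and $ww''=t+\psi(t)$. Its even extension is $C^2$. By \eqref{A}, $v=-\log w(x_1)$ has $\lambda(A[v])=(\psi(t),-t,\dots,-t)$, so it is an entire solution.

\section{A Lipschitz counterexample}\label{sec-counter}

\begin{proof}[Proof of Theorem \ref{counter}]
Write $n=2k+3$ with $k\ge2$, and view $\bS^n$ as the unit sphere of $\mathbb C^{k+2}$. Let $z\cdot z'=\sum_jz_jz_j'$. We show that for $a<1$ close to $1$ the metric
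\[
w^{-2}g_{\bS^n},\qquad w=(1+ar)^{1/(2a)},\qquad r=|z\cdot z|\in[0,1],
\]
is a viscosity solution for a suitable $f$. The function $w$ is Lipschitz, and it is smooth off the codimension two submanifold $\mathcal M=\{z\cdot z=0\}$. It is not differentiable on $\mathcal M$, so its stereographic image is not a bubble.

\textbf{Step 1:} The eigenvalues off $\mathcal M$. Every point has the form
\[
z=e^{i\varphi}\big(\cos(\tfrac\pi4-s)\,u_1+i\sin(\tfrac\pi4-s)\,u_2\big),\qquad 0\le s\le\tfrac\pi4,
\]
with $u_1,u_2\in\bR^{k+2}$ orthonormal. Here $r=\sin2s$, and $s$ is the distance to $\mathcal M$. The level sets of $s$ are the isoparametric hypersurfaces of \cite{No}. On their tangent spaces, $\nabla^2s$ has eigenvalues $\cot(s+j\pi/4)$, $j=0,1,2,3$, with multiplicities $1,k,1,k$. With $c=\sqrt{1-r^2}$, these are
\[
\frac{1+c}r,\qquad\frac{1-r}c,\qquad-\frac{1-c}r,\qquad-\frac{1+r}c .
\]
Let $b=1+ar$ and $N=\frac12b^{1/a-2}$. Then $\p_s\log w=c/b$ and $\p_s^2\log w=-2(r+a)/b^2$. By \eqref{A}, the eigenvalue vector $\lambda(r)$ of the metric, for $0<r\le1$, consists of
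\begin{align*}
\nu_\pm&=N\big(b^2-c^2+2b(c^2\pm c)/r\big)&&\text{(once each)},\\
\nu_1&=N\big(b^2-c^2+2b(1-r)\big)&&(k\text{ times}),\\
\nu_2&=N\big(b^2-c^2-2b(1+r)\big)&&(k\text{ times}),\\
\nu_0&=N\big(b^2+c^2-4(r+a)\big)&&\text{(once)}.
\end{align*}
Clearly $\nu_+\ge\nu_1\ge\nu_-$. For $a=1$ we have $\nu_\pm=(1\pm c)/r$, $\nu_1=1$ and $\nu_2=\nu_0=-1$. For $0<a<1$,
\begin{equation}\label{nu}
\nu_1(0)=1,\qquad\nu_1'(r)=\tfrac12b^{1/a-3}(1-a)\,r\,\big(2a+(1-a)r\big)>0 .
\end{equation}

\textbf{Step 2:} Two monotone quantities. Let $\Sigma(r)=\sigma_1(\lambda(r))$ and $S(\lambda)=-\sum_ie^{-2\lambda_i}$. Both $r\Sigma(r)$ and $S(\lambda(r))$ are smooth in $(a,r)\in[\frac12,1]\times[0,1]$. Indeed, near $r=1$ they are even in $c$, and near $r=0$ the functions $\nu_-$ and $r\nu_+>0$ are smooth.

For $a=1$ we have $r\Sigma=2-r$ and, with $1/r=\cosh\tau$,
\[
\frac d{dr}S(\lambda(r))=\frac{4e^{-2/r}}{r^2}\,\frac{\sinh(2\sinh\tau-\tau)}{\sinh\tau}.
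\]
This is positive on $[0,1]$; its values at $r=0$ and $r=1$ are $1$ and $4e^{-2}$. So we can fix $a<1$ close to $1$ such that, on $(0,1]$,
\begin{equation}\label{mono}
\Sigma>0,\quad\Sigma'<0,\quad\Sigma(0+)=\infty,\quad\frac d{dr}S(\lambda(r))\ge c_0>0,\quad\nu_0,\nu_2<0 .
\end{equation}

\textbf{Step 3:} The equation. Let $\vartheta(t)=e^{-1/(t-1)}$ for $t>1$ and $\vartheta(t)=0$ for $t\le1$. Put
\[
G(\lambda)=\sigma_3\big(\vartheta(\lambda_1),\dots,\vartheta(\lambda_n)\big).
\]
This function is smooth, symmetric and non-decreasing. It is positive exactly when at least three entries of $\lambda$ exceed $1$. By \eqref{nu} and $k\ge2$, $G(\lambda(r))$ is positive on $(0,1]$. It is smooth there, being even in $c$. For small $r$ we have $\nu_-<1$, so
\[
G(\lambda(r))=\tbinom k2\vartheta(\nu_+)\vartheta(\nu_1)^2+\tbinom k3\vartheta(\nu_1)^3 .
\]
As $r\to0$, $(\log\vartheta(\nu_+))'$ is bounded, while $(\log\vartheta(\nu_1))'=\nu_1'/(\nu_1-1)^2\to\infty$. Thus $\frac d{dr}\log G(\lambda(r))$ is bounded below on $(0,1]$.

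By \eqref{mono}, for a large constant $M$ the non-decreasing function $m=Ge^{MS}$ satisfies $\frac d{dr}m(\lambda(r))>0$ on $(0,1]$. Therefore $m(\lambda(r))=\Lambda(\Sigma(r))$, where $\Lambda$ is smooth and positive on $[\Sigma(1),\infty)$ and $\Lambda'<0$. Extend $\Lambda$ smoothly to $(0,\infty)$, with $\Lambda'<0$ and $\Lambda(0+)=\infty$. Define
\[
f(\lambda)=\frac{1+m(\lambda)}{1+\Lambda(\sigma_1(\lambda))},\qquad\lambda\in\Gamma_1 .
\]
Then $f$ is smooth and symmetric, $f_i>0$, and $f$ extends continuously by $0$ to $\p\Gamma_1$. Condition \eqref{K} holds since $\psi(t)\ge(n-1)t$. By construction $f(\lambda(r))=1$, so the equation holds classically off $\mathcal M$.

\textbf{Step 4:} The equation on $\mathcal M$. We have $w=1$ on $\mathcal M$ and $w\ge1+\frac12\sin2s$. So no $C^2$ function touches $w$ from above at a point of $\mathcal M$, and the supersolution condition holds there trivially.

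Let $\phi$ touch $w$ from below at $z\in\mathcal M$. Then $\nabla\phi(z)$ lies in the normal space of $\mathcal M$, which is the complex line spanned by the complex conjugate of $z$. Let $\gamma$ be a unit speed curve in $\mathcal M$ with $\gamma(0)=z$ and $\gamma'(0)=\xi$. Differentiating $\gamma\cdot\gamma=0$ twice gives $|z\cdot\gamma''(0)|=|\xi\cdot\xi|\le1$. Since $(\phi\circ\gamma)''(0)\le0$, we get $\nabla^2\phi(\xi)\le|\nabla\phi|$. By \eqref{A},
\[
A_z(\xi)\le|\nabla\phi|+\tfrac12\big(1-|\nabla\phi|^2\big)\le1\qquad\text{for all unit }\xi\in T_z\mathcal M .
\]
As $\mathcal M$ has codimension two, at most two eigenvalues of $A_z$ exceed $1$. Hence $m(\lambda(A_z))=0$ and $F(A_z)<1$. This is the subsolution condition.
\end{proof}

\begin{remark}
The same metric solves an equation that is homogeneous of degree one. Order $\lambda_1\ge\dots\ge\lambda_n$. Along $\lambda(r)$ we have $\lambda_3=\nu_1$, which by \eqref{nu} and \eqref{mono} is a function of $\sigma_1$ with negative derivative and values above $1$. Extend it to all $\sigma_1>0$, keeping these properties, so that it tends to $\infty$ at $0$. Let $f$ be the homogeneous function of $(\sigma_1,\lambda_3)$ of degree one that equals $1$ on its graph. Then $f$ satisfies \eqref{f} on the cone $\{\sigma_1>0,\ \lambda_3>0\}\subset\Gamma_1$. Since $f\le\lambda_3$ there, Step 4 applies.
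\end{remark}

\end{document}
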